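\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bF}{{\mathbf{F}}}
\newcommand{\bN}{{\mathbf{N}}}
\newcommand{\bO}{{\mathbf{O}}}
\newcommand{\bZ}{{\mathbf{Z}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\AGL}{{\operatorname{AGL}}}
\newcommand{\oG}{{\overline{G}}}

\begin{document}

\title{The non-coprime $k(GV)$-problem for $p$-solvable linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E45, 20C15, 20D10}

\begin{abstract}
Let $V$ be a finite faithful module in characteristic $p$ for a finite group $G$, and let $k(GV)$ be the number of conjugacy classes of the semidirect product. The $k(GV)$-theorem says that $k(GV)\le |V|$ if $p$ does not divide $|G|$. The non-coprime $k(GV)$-problem asks when this inequality holds under the weaker assumption that $\bO_p(G)=1$. In this paper we study the problem for $p$-solvable groups. Examples show that the inequality can fail for $p=2$ and $p=3$. We prove that it holds for every prime $p\ge5$, and that it is strict when $p$ divides $|G|$. It follows that for $p\ge5$ a $p$-solvable group $G$ with $\bO_{p'}(G)=1$ has at most $|\bO_p(G)|$ conjugacy classes.
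\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

Let $p$ be a prime and let $V$ be a finite faithful $\FF_pG$-module for a finite group $G$. We write $GV$ for the semidirect product and $k(X)$ for the number of conjugacy classes of a finite group $X$. The $k(GV)$-theorem states that $k(GV)\le|V|$ whenever $p\nmid|G|$. Its proof was completed in \cite{GMRS}, after work of Kn\"orr \cite{Knorr}, Robinson and Thompson \cite{RT} and many others. The non-coprime $k(GV)$-problem (see Guralnick and Tiep \cite{GT}) asks when the inequality remains true if $p$ divides $|G|$ but $\bO_p(G)=1$. This last condition holds, for instance, if $V$ is completely reducible.

For $p$-solvable $G$ and completely reducible $V$, Kov\'acs and Robinson \cite{KR} prove that $k(GV)\le c^{\dim V}|V|$ for an absolute constant $c$, and Liebeck and Pyber \cite{LP} show that one may take $c=103$. Guralnick and Tiep \cite{GT} treat almost quasisimple groups, Keller \cite{Keller} develops inductive tools for imprimitive modules, and Guralnick and Mar\'oti \cite{GM} obtain bounds that are linear in $|V|$ in various cases. To our knowledge, the best bound available for all $p$-solvable groups with $\bO_p(G)=1$ has been
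\begin{equation}\label{eq:nagao}
k(GV)\le |V|\,|G|_p .
\end{equation}
This is an instance of Brauer's $k(B)$-conjecture for $p$-solvable groups, which follows from the $k(GV)$-theorem by an argument of Nagao \cite{Nagao}.

We begin with two well-known examples, which show that some hypotheses are needed to remove the factor $|G|_p$.
\begin{enumerate}
\item Example $1$: Let $G=\GL_2(p)$ and $V=\FF_p^2$. Then $G$ is transitive on the nonprincipal characters of $V$, with stabilizer $\AGL_1(p)$. Hence $k(GV)=(p^2-1)+p>|V|$. Here $\bO_p(G)=1$, and $G$ is $p$-solvable exactly when $p\le3$.
\item Example $2$: Let $G$ be generated by a transvection of $V=\FF_p^2$. Then $GV$ is nonabelian of order $p^3$, and again $k(GV)=p^2+p-1>|V|$. Here $G$ is solvable, but $\bO_p(G)\ne1$.
\end{enumerate}

These examples leave open the case where $G$ is $p$-solvable, $\bO_p(G)=1$ and $p\ge5$. Our main theorem says that in this case there are no exceptions. It therefore determines the primes for which the non-coprime $k(GV)$-inequality holds for all $p$-solvable groups.

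\begin{theorem}\label{thm:main}
Let $p\ge5$ be a prime, let $G$ be a finite $p$-solvable group with $\bO_p(G)=1$, and let $V$ be a finite faithful $\FF_pG$-module. Then $k(GV)\le|V|$. If $p$ divides $|G|$, then $k(GV)<|V|$.
\end{theorem}

We do not assume that $V$ is completely reducible. As a first consequence, the defect group in Brauer's bound for the principal block can be replaced by a subgroup that is in general much smaller.

\begin{cor}\label{cor:block}
Let $p\ge5$ and let $G$ be a finite $p$-solvable group. If $\bO_{p'}(G)=1$, then $k(G)\le|\bO_p(G)|$. In general, the principal $p$-block of $G$ contains at most $|\bO_{p',p}(G):\bO_{p'}(G)|$ irreducible characters.
\end{cor}

Guralnick and Robinson \cite{GR} show that $k(G)/|G|\le|G:\bF(G)|^{-1/2}$ for every finite group $G$. For solvable groups, and away from the primes $2$ and $3$, we obtain the exponent $-1$. The groups $\AGL_1(p)$ show that this is best possible.

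\begin{cor}\label{cor:fitting}
Let $G$ be a finite solvable group. Then
\[k(G)\le|\bF(G)|\cdot|G:\bF(G)|_{\{2,3\}}.\]
If $|\bF(G)|$ is prime to $6$, then $k(G)\le|\bF(G)|$.
\end{cor}

Our approach resembles the work of Keller and Yang \cite{KY} on regular and $p$-regular orbits. We use none of their results, but two of our steps have analogues there. The first is to control a whole stabilizer by information at a single prime, covering the points outside $p$-regular orbits by the fixed sets of $p$-elements. We do this for the action of $\bO_{p',p}(G)$ on the characters of $\bO_{p'}(G)V$ (Theorem~\ref{thm:key}). The second is to work through an induced module one summand at a time, multiplying a given element by elements that act on a single summand. Keller and Yang do this to produce fixed vectors, and we do it to remove them (Proposition~\ref{prop:coset}). The classification of finite simple groups enters through the $k(GV)$-theorem and through Lemma~\ref{lem:nilpotent}.

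\section{Notation and Lemmas} \label{sec:lemmas}

We first list the published results that we need. We then prove two estimates, one for the number of characters fixed by a $p$-element and one for its fixed space.

Notation: All groups are finite and act on the right.
\begin{enumerate}
\item $\kappa(X)=|X|\,k(X)$ is the number of commuting pairs of elements of $X$.
\item $X_\omega$ is the stabilizer in $X$ of a point or character $\omega$.
\item $V^*=\Irr(V)$ is the dual of a finite $\FF_pX$-module $V$. We identify $V^{**}$ with $V$.
\item If $u$ acts linearly on $W$, then $[W,u]=W(u-1)$. Its dimension is the codimension of $\bC_W(u)$.
\end{enumerate}

\begin{theorem}\label{thm:coprime}
If a $p'$-group $G$ acts faithfully on a finite elementary abelian $p$-group $V$, then $k(GV)\le|V|$.
\end{theorem}
\begin{proof}
This is the $k(GV)$-theorem; see \cite{GMRS} and \cite{Schmid}.
\end{proof}

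\begin{lemma}\label{lem:gallagher}
Let $M\unlhd X$ and $D\le X$.

a) At most $k(X_\theta/M)$ irreducible characters of $X$ lie over a given $\theta\in\Irr(M)$. Consequently
\[k(X)\le\frac1{|X:M|}\sum_{\theta\in\Irr(M)}\kappa(X_\theta/M).\]
Equality holds if $M$ is abelian and complemented in $X$.

b) $k(X)\le k(M)\,k(X/M)$ and $\kappa(X)\le|M|^2\kappa(X/M)$.

c) $\kappa(D)\le\kappa(X)\le|X:D|^2\kappa(D)$.
\end{lemma}
\begin{proof}
The first statement of a), and the inequalities $k(X)\le k(M)k(X/M)$ and $k(X)\le|X:D|k(D)$, are in \cite{Gallagher}. Summing over the $X$-orbits on $\Irr(M)$ gives the displayed formula. If $M$ is abelian and complemented, then every $\theta$ extends to $X_\theta$, so exactly $k(X_\theta/M)$ characters lie over it. The rest follows from the definition of $\kappa$.
\end{proof}

In particular, every finite $\FF_pX$-module $U$ satisfies
\begin{equation}\label{eq:affine}
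k(XU^*)=\frac1{|X|}\sum_{a\in U}\kappa(X_a).
\end{equation}

\begin{lemma}\label{lem:HH}
Let $X$ be $p$-solvable.

a) If $\bO_p(X)=1$, then $\bC_X(\bO_{p'}(X))\le\bO_{p'}(X)$.

b) If $\bO_{p'}(X)=1$ and $P=\bO_p(X)$, then $X/P$ acts faithfully on $P/\Phi(P)$.
\end{lemma}
\begin{proof}
These are \cite[Lemmas 1.2.3 and 1.2.5]{HH}.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $V$ be a finite faithful $\FF_pG$-module, let $N$ be a normal $p'$-subgroup of $G$, and let $u\in G$ be a $p$-element. Then $u$ fixes at most $|\bC_{V^*}(u)|$ irreducible characters of $NV$.
\end{lemma}
\begin{proof}
Put $C=\bC_N(u)$ and $W_0=\bC_{V^*}(u)$. A $u$-invariant character of $NV$ lies over a $u$-invariant $N$-orbit in $V^*$. By Glauberman's lemma \cite[13.8 and 13.9]{Isaacs}, such an orbit meets $W_0$ in exactly one $C$-orbit.

Let $\lambda\in W_0$, and let $\hat\lambda$ be the extension of $\lambda$ to $N_\lambda V$ that is trivial on $N_\lambda$. The map $\psi\mapsto(\hat\lambda\psi)^{NV}$ is a $u$-equivariant bijection from $\Irr(N_\lambda)$ onto the set of irreducible characters of $NV$ over $\lambda$. By the Glauberman correspondence \cite[13.1]{Isaacs}, $u$ fixes exactly $k(C_\lambda)$ members of $\Irr(N_\lambda)$. We sum over the $C$-orbits on $W_0$ and use \eqref{eq:affine}. This shows that $u$ fixes exactly $k(CW_0^*)$ irreducible characters of $NV$.

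The $p'$-group $\bC_C(W_0)$ commutes with $u$ and centralizes $\bC_{V^*}(u)$. By Thompson's $A\times B$ lemma \cite[Theorem 5.3.4]{Gorenstein} it centralizes $V^*$, so it is trivial. Thus $C$ is faithful on $W_0$, and Theorem~\ref{thm:coprime} gives $k(CW_0^*)\le|W_0|$.
\end{proof}

The next lemma is a standard reduction in the theory of coprime action.

\begin{lemma}\label{lem:nilpotent}
If a $p$-group $Q$ acts faithfully on a $p'$-group $N$, then $Q$ acts faithfully on some $Q$-invariant nilpotent subgroup of $N$.
\end{lemma}
\begin{proof}
Let $L$ be a component of $N$. The group $Q_L$ that $\bN_Q(L)$ induces on the simple $p'$-group $L/\bZ(L)$ is cyclic by \cite[Theorem 7.1.2]{GLS}. Since $L/\bZ(L)$ is generated by $Q_L$-invariant Sylow subgroups, it has a nontrivial $Q_L$-invariant Sylow subgroup $M_L/\bZ(L)$ on which $Q_L$ is faithful. We make this choice for one component in each $Q$-orbit and transport it to the others by conjugation. The subgroup $M$ generated by $\bF(N)$ and all the $M_L$ is $Q$-invariant. It is a central product of nilpotent groups, so it is nilpotent.

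Suppose that $y\in Q$ centralizes $M$. Then $M_L\le L\cap L^y$ and $M_L\not\le\bZ(L)$, so $y$ normalizes every component $L$. By the choice of $M_L$, it centralizes $L/\bZ(L)$, and hence the perfect group $L$. Thus $y$ centralizes $\bF^*(N)$, and $[N,y]\le\bC_N(\bF^*(N))\le\bF^*(N)$. It follows that $[N,y]=[N,y,y]=1$, so $y=1$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $p\ge5$, and let a group $R$ of order $p^t>1$ act faithfully on an abelian $p'$-group $A$. Then $|A|\ge8\cdot5^{t-1}$.
\end{lemma}
\begin{proof}
We use induction on $|A|$. Since $R$ is faithful on $A/\Phi(A)$, we may assume that $\Phi(A)=1$. Suppose that $A=A_1\times A_2$ with $A_1$ and $A_2$ nontrivial and $R$-invariant, and let $R$ induce a group of order $p^{t_i}$ on $A_i$. If some $t_i$ is zero, we apply induction to the other factor. Otherwise $|A|\ge64\cdot5^{t_1+t_2-2}\ge8\cdot5^{t-1}$. So we may assume that $A$ is irreducible.

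If $R$ is cyclic, then it acts fixed point freely, so $|A|$ is a prime power congruent to $1$ modulo $p^t$. For $p\ge7$ we get $|A|\ge7^t+1\ge8\cdot5^{t-1}$. For $p=5$ we get $|A|>2\cdot5^t$, because $5^t+1\equiv2\pmod4$ is not a prime power.

If $R$ is not cyclic, then it has a normal elementary abelian subgroup $E$ of order $p^2$, as $p$ is odd. The restriction of $A$ to $E$ is not homogeneous, and $|R:\bC_R(E)|\le p$. So there are exactly $p$ homogeneous components, and $\bC_R(E)$ induces on each of them a group of the same order $p^s>1$. Then $t\le1+ps$, and by induction $|A|\ge(8/5)^p\,5^{ps}\ge8\cdot5^{t-1}$.
\end{proof}

Bounds for the order of a Sylow $p$-subgroup of a $p$-solvable linear group in terms of the dimension are classical; see \cite{Wolf}. We need a bound in terms of the fixed space of a single element. For the induction to work, we must be able to find this element in any prescribed coset.

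\begin{prop}\label{prop:coset}
Let $\KK$ be an algebraically closed field of characteristic $p\ge5$. Let $H=M\rtimes R$, where $M$ is a nilpotent $p'$-group and $R$ is a $p$-group, and let $W$ be a finite-dimensional faithful completely reducible $\KK H$-module. If $Q\unlhd R$ and $x\in R$, then there is $u\in xQ$ such that
\[\dim[W,u]\ge3\log_p|Q|.\]
\end{prop}
\begin{proof}
We use induction on $n=\dim W$, and we may assume that $Q>1$. When we apply induction to a module that is not faithful, we apply it to the group induced on that module. A $p$-element always has a nonzero fixed vector, so the case $Q=R$ of the inductive hypothesis gives the following.

\medskip
($*$) Suppose that a subgroup of $H$ acts irreducibly on a subspace of dimension $m<n$. If a Sylow $p$-subgroup of the induced group has order $p^s$, then $3s\le m-1$.

\medskip
(1) \emph{The assertion holds if $W$ is reducible.}

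Write $W=W_1\oplus W_2$ with nonzero submodules $W_i$, and put $Q_1=\bC_Q(W_1)\unlhd R$. By induction there is $u_1\in xQ$ with $\dim[W_1,u_1]\ge3\log_p|Q:Q_1|$. Since $Q_1$ is faithful on $W_2$, induction also gives $u\in u_1Q_1$ with $\dim[W_2,u]\ge3\log_p|Q_1|$. The elements $u$ and $u_1$ agree on $W_1$, so (1) follows by adding the two inequalities.

\medskip
From now on $W$ is irreducible. If $W$ is imprimitive, then it is induced from an irreducible module $W_1$ of a maximal subgroup $H_0$ of $H$. In that case we write $m=\dim W_1$.

\medskip
(2) \emph{The assertion holds if $W$ is imprimitive and $M\le H_0$.}

Here $H_0=MR_0$ with $|R:R_0|=p$, and $W=W_1\oplus\dots\oplus W_p$ is a sum of irreducible $H_0$-modules. If $xQ\subseteq R_0$, then $Q\le R_0$, and we apply (1) to $H_0$. Otherwise we may assume that $x\notin R_0$, so that $x$ permutes the $W_i$ cyclically. Let $Q_1$ consist of the elements of $Q\cap R_0$ that act trivially on $W_2,\dots,W_p$. Then $Q_1\unlhd R_0$, and $Q_1$ is faithful on $W_1$. Applying ($*$) to each of $W_2,\dots,W_p$, we obtain
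\[3\log_p|Q:Q_1|\le3+(p-1)(m-1)\le(p-1)m.\]
By induction there is $y\in Q_1$ with $\dim[W_1,x^py]\ge3\log_p|Q_1|$. Put $u=xy$. Since $y$ acts only on $W_1$, the element $u^p$ acts on $W_1$ as $x^py$. Projection to $W_1$ maps $\bC_W(u)$ isomorphically onto $\bC_{W_1}(u^p)$. Therefore
\[\dim[W,u]=(p-1)m+\dim[W_1,x^py]\ge3\log_p|Q|.\]

\medskip
(3) \emph{The assertion holds if $W$ is imprimitive and $M\not\le H_0$.}

Now $H=MH_0$. Replacing $W_1$ by a translate, we may assume that $R\le H_0$. Put $M_0=M\cap H_0$. As $M$ is nilpotent, $\bN_M(M_0)>M_0$, and the maximality of $H_0$ gives $M_0\unlhd H$. It also shows that $A=M/M_0$ is a chief factor of $H$, so $A$ is abelian. The translates of $W_1$ are indexed by $A$, and $R$ permutes them as it permutes $A$ by conjugation.

Let $R_0=\bC_R(A)$. By coprime action $M=M_0\bC_M(R_0)$, so every translate of $W_1$ is isomorphic to $W_1$ as an $R_0$-module. Thus $R_0$ is faithful on $W_1$. If $xQ\subseteq R_0$, then $Q\le R_0$, and we are done by induction applied to the $H_0$-module $W_1$.

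Otherwise choose $u\in xQ\setminus R_0$. Write $|R:R_0|=p^s$ and $a=|A|$. Then $s\ge1$, and $a\ge8s$ by Lemma~\ref{lem:order}. Since $|A:\bC_A(u)|=|[A,u]|\ge6$, the element $u$ has at most $a/6+a/5<a/2$ cycles on the translates of $W_1$. Each cycle contributes at most $m$ to $\dim\bC_W(u)$. Using ($*$) for $R_0$, we conclude that
\[\dim[W,u]\ge\frac{am}2=\frac{am}8+\frac{3am}8\ge m+3s\ge3\log_p|R|.\]

\medskip
(4) \emph{The assertion holds if $W$ is primitive.}

Write $|R|=p^t$. The coset $xQ$ contains an element $u\ne1$. Let $z$ be a power of $u$ of order $p$. Since $\bC_W(u)\le\bC_W(z)$, it suffices to show that $\dim[W,z]\ge3t$. We follow the counting argument of Hall and Higman \cite{HH}.

The restriction of $W$ to $M$ is homogeneous. As $H/M$ is a $p$-group, it is irreducible by Green's theorem \cite[Theorem 8.11]{Navarro}. Every abelian normal subgroup of $H$ acts by scalars. If $M$ had class $c\ge3$, then $\gamma_{c-1}(M)$ would be a noncentral abelian normal subgroup. So $A=M/\bZ(M)$ is abelian, and commutation defines a nondegenerate $R$-invariant alternating form on $A$ with values in the cyclic group $\bZ(M)$. A transversal of $\bZ(M)$ in $M$ spans $\End_\KK(W)$. It is linearly independent, because its members are eigenvectors for conjugation by $M$ that afford distinct characters. Hence $|A|=n^2$.

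An element of $R$ that centralizes $A$ also centralizes $M$ by coprime action, so it is a scalar and is trivial. Thus $R$ is faithful on $A$, and Lemma~\ref{lem:order} gives
\begin{equation}\label{eq:nt}
n^2\ge8\cdot5^{t-1}.
\end{equation}

The decomposition $A=\bC_A(z)\times[A,z]$ is orthogonal, so $|[A,z]|=e^2$ for an integer $e>1$. As $z$ acts fixed point freely on $[A,z]$, we have $e^2\equiv1\pmod p$. Hence $n\ge e\ge p-1$. Conjugation by $z$ permutes the lines spanned by our basis of $\End_\KK(W)$ as it permutes $A$, and each orbit contributes one dimension to the fixed space. So the centralizer of $z$ in $\End_\KK(W)$ has dimension
\[d=\frac{n^2}p+\frac{p-1}p\cdot\frac{n^2}{e^2}.\]
For $1\le j\le p$ let $b_j$ be the number of Jordan blocks of $z$ of size at least $j$. Then $\sum b_j=n$ and $b_1=\dim\bC_W(z)$. By the Cauchy--Schwarz inequality,
\[d=\sum_{j=1}^pb_j^2\ge b_1^2+\frac{(n-b_1)^2}{p-1}=\frac{n^2}p+\frac p{p-1}\Bigl(b_1-\frac np\Bigr)^2.\]
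Comparing the two formulas, we find that $b_1-n/p\le(p-1)n/(pe)\le n/p$. Thus
\begin{equation}\label{eq:jordan}
\dim[W,z]\ge\Bigl\lceil\frac{(p-2)n}p\Bigr\rceil\ge\Bigl\lceil\frac{3n}5\Bigr\rceil.
\end{equation}

If $t=1$, we are done because $n\ge4$. If $t\ge3$, then \eqref{eq:nt} forces the integer $n$ to be at least $5t$, and we are done. If $t=2$, then $n\ge7$ by \eqref{eq:nt}, and \eqref{eq:jordan} suffices when $n\ge9$. There remains the case $t=2$ and $n\in\{7,8\}$. As $R$ is faithful on $A/\Phi(A)$, the number $p^2$ then divides
\[|\GL_2(7)|=2^5\cdot3^2\cdot7\qquad\text{or}\qquad|\GL_6(2)|=2^{15}\cdot3^4\cdot5\cdot7^2\cdot31,\]
respectively. So $n=8$ and $p=7$, and \eqref{eq:jordan} gives $\dim[W,z]\ge\lceil40/7\rceil=6$. This proves (4) and the proposition.
\end{proof}

\begin{cor}\label{cor:element}
Let $p\ge5$, let $W$ be a finite faithful $\FF_pG$-module, and let $N$ be a normal $p'$-subgroup of $G$ with $\bC_G(N)\le N$. Then every $p$-subgroup $Q$ of $G$ contains an element $u$ such that $|W:\bC_W(u)|\ge|Q|^3$.
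\end{cor}
\begin{proof}
The group $Q$ is faithful on $N$. By Lemma~\ref{lem:nilpotent} it is faithful on a $Q$-invariant nilpotent subgroup $M\le N$. Then $H=MQ$ satisfies $\bO_p(H)=1$. Let $\KK$ be an algebraic closure of $\FF_p$, and let $W'$ be the direct sum of the composition factors of the $\KK H$-module $W\otimes\KK$. The kernel of $H$ on $W'$ is a normal $p$-subgroup, so $W'$ is faithful. Proposition~\ref{prop:coset} yields $u\in Q$ with $\dim_\KK[W',u]\ge3\log_p|Q|$. Finally, $\dim_{\FF_p}[W,u]\ge\dim_\KK[W',u]$, since the rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks.
\end{proof}

\section{Main Theorem} \label{sec:maintheorem}

The following comparison is the heart of the proof. It removes two layers from the upper $p$-series of $G$ without decreasing the ratio $k(GV)/|V|$. It does not require $G$ to be $p$-solvable.

\begin{theorem}\label{thm:key}
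Let $p\ge5$ and let $V$ be a finite faithful $\FF_pG$-module. Put $N=\bO_{p'}(G)$ and assume that $\bC_G(N)\le N$. Write
\[\oG=G/N,\qquad P=\bO_p(\oG),\qquad Y=\oG/P,\qquad U=P/\Phi(P).\]
Then
\[\frac{k(GV)}{|V|}\le\frac{k(YU^*)}{|U|},\]
and the inequality is strict if $P>1$.
\end{theorem}
\begin{proof}
The group $\oG$ acts on $\Irr(NV)$. For $y\in P$, let $f(y)\ge1$ be the number of characters in $\Irr(NV)$ fixed by $y$, and let $Y(y)$ be the stabilizer in $Y$ of $y\Phi(P)\in U$. Both $f(y)$ and $\kappa(Y(y))$ depend only on the $\oG$-conjugacy class of $y$.

We claim that every $\theta\in\Irr(NV)$ satisfies
\[(\dagger)\qquad\kappa(\oG_\theta)\le\sum_{y\in P_\theta}\frac{|V|}{f(y)}\,\kappa(Y(y)),\]
with strict inequality if $P_\theta>1$.

Put $T=\oG_\theta$ and $Q=P_\theta=T\cap P$. A Sylow $p$-subgroup of the preimage of $Q$ in $G$ maps isomorphically onto $Q$. We apply Corollary~\ref{cor:element} to this subgroup and the module $V^*$, and then use Lemma~\ref{lem:fixed}. This gives $x\in Q$ with
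\begin{equation}\label{eq:choice}
|Q|^3\le\frac{|V|}{f(x)}.
\end{equation}
If $Q>1$, the element supplied by Corollary~\ref{cor:element} is nontrivial, so $x\ne1$.

Let $\Omega$ be the $T$-conjugacy class of $x$, and let $D=\bC_T(x)$. Since $Q\unlhd T$, we have $\Omega\subseteq Q$. Also $|T:D|=|\Omega|$, $D\cap P\le Q$ and $DP/P\le Y(x)$. By Lemma~\ref{lem:gallagher} b) and c),
\[\kappa(T)\le|\Omega|^2\kappa(D)\le|\Omega|^2|Q|^2\kappa(DP/P)\le|\Omega|\,|Q|^3\kappa(Y(x)).\]
Together with \eqref{eq:choice}, this shows that
\[\kappa(T)\le\sum_{y\in\Omega}\frac{|V|}{f(y)}\,\kappa(Y(y)).\]
All terms on the right side of $(\dagger)$ are positive, and $1\in Q\setminus\Omega$ if $Q>1$. The claim follows.

We now sum $(\dagger)$ over all $\theta\in\Irr(NV)$. An element $y\in P$ lies in $P_\theta$ for exactly $f(y)$ characters $\theta$, so the denominators cancel. Using \eqref{eq:affine}, we obtain
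\[\sum_\theta\kappa(\oG_\theta)\le|V|\sum_{y\in P}\kappa(Y(y))=|V|\,|\Phi(P)|\sum_{a\in U}\kappa(Y_a)=|V|\,|\Phi(P)|\,|Y|\,k(YU^*).\]
By Lemma~\ref{lem:gallagher} a), applied to $NV\unlhd GV$, the left side is at least $|\oG|\,k(GV)$. Since $|\oG|=|\Phi(P)|\,|U|\,|Y|$, the inequality of the theorem follows. If $P>1$, then $(\dagger)$ is strict for the principal character, and so the final inequality is strict.
\end{proof}

\begin{rem}\label{rem:open}
Two questions are not answered by our arguments.

(a) What is the best bound for $p$-solvable groups when $p=2$ or $p=3$? By the Appendix, no bound of the form $c|V|$ holds. We do not know whether $k(GV)\le|V|$ for all groups of odd order when $p=3$.

(b) Which groups that are not $p$-solvable satisfy $k(GV)\le|V|$? Theorem~\ref{thm:key} transfers this question to a smaller group when $\bO_{p'}(G)$ contains its centralizer, but it says nothing about groups such as those in Example $1$.
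\end{rem}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $|G|$. If $p\nmid|G|$, the assertion is Theorem~\ref{thm:coprime}. So assume that $p$ divides $|G|$. By Lemma~\ref{lem:HH} a), Theorem~\ref{thm:key} applies, and we use its notation. The group $\oG$ is nontrivial and $p$-solvable with $\bO_{p'}(\oG)=1$, so $P>1$. The group $Y$ is $p$-solvable, $\bO_p(Y)=1$ and $|Y|<|G|$. By Lemma~\ref{lem:HH} b) it acts faithfully on $U$, and hence on $U^*$. By induction $k(YU^*)\le|U|$, and Theorem~\ref{thm:key} gives $k(GV)<|V|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:block}]
Suppose that $\bO_{p'}(G)=1$. Put $P=\bO_p(G)$, $V=P/\Phi(P)$ and $H=G/P$. Then $\bO_p(H)=1$, and $H$ is faithful on $V$ by Lemma~\ref{lem:HH} b). Lemma~\ref{lem:gallagher} a) shows that $G/\Phi(P)$ has at most as many classes as the split extension $HV$. By Lemma~\ref{lem:gallagher} b) and Theorem~\ref{thm:main},
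\[k(G)\le k(\Phi(P))\,k(HV)\le|\Phi(P)|\,|V|=|P|.\]
In general, every irreducible character in the principal block has $\bO_{p'}(G)$ in its kernel. So the second statement follows from the first, applied to $G/\bO_{p'}(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fitting}]
We have $k(G)\le|\Phi(G)|\,k(G/\Phi(G))$ and $\bF(G/\Phi(G))=\bF(G)/\Phi(G)$, so we may assume that $\Phi(G)=1$. By Gasch\"utz's theorem, $G=\bF(G)\rtimes H$, where $H$ acts faithfully on $\bF(G)=V_1\times\dots\times V_r$ and each $V_i$ is an irreducible $H$-module, say of characteristic $p_i$. For $0\le i\le r$ put
\[H_i=\bC_H(V_1\times\dots\times V_i),\qquad L_i=(V_{i+1}\times\dots\times V_r)H_i.\]
Then $G=L_0\ge L_1\ge\dots\ge L_r=1$ is a normal series. Its factor $L_{i-1}/L_i$ is isomorphic to $X_iV_i$, where $X_i=H_{i-1}/H_i$. The group $X_i$ acts on $V_i$ as a normal subgroup of the irreducible group $H/\bC_H(V_i)$, so it is faithful and $\bO_{p_i}(X_i)=1$.

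If $p_i\ge5$, then $k(X_iV_i)\le|V_i|$ by Theorem~\ref{thm:main}. If $p_i\le3$, then $k(X_iV_i)\le|V_i|\,|X_i|_{p_i}$ by \eqref{eq:nagao}. Since $\prod|X_i|=|G:\bF(G)|$, both statements follow from Lemma~\ref{lem:gallagher} b).
\end{proof}

\section{Appendix} \label{sec:appendix}

For $p\le3$ our proof breaks down at Corollary~\ref{cor:element}, since a transvection $u\in\GL_2(p)$ satisfies $|V:\bC_V(u)|=p$. The usual wreath product construction shows that Theorem~\ref{thm:main} then fails by an unbounded factor, even for irreducible modules.

\medskip
EXAMPLE. Let $p\in\{2,3\}$ and $m\ge1$. The solvable group $G=\GL_2(p)\wr Z_m$ acts faithfully and irreducibly on $V=\FF_p^{2m}$, and
\[\frac{k(GV)}{|V|}\ge\frac1m\Bigl(1+\frac{p-1}{p^2}\Bigr)^m.\]

\begin{proof}
As a module for the base group, $V$ is a direct sum of $m$ pairwise non-isomorphic irreducible modules, and $Z_m$ permutes them transitively. Hence $V$ is irreducible. The group $GV$ has a normal subgroup of index $m$ that is a direct product of $m$ copies of $\AGL_2(p)$. By Example $1$ this subgroup has $(p^2+p-1)^m$ conjugacy classes, and each class of $GV$ contains at most $m$ of them.
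\end{proof}

\begin{thebibliography}{99}

\bibitem{Gallagher} P. X. Gallagher, \emph{The number of conjugacy classes in a finite group}, Math. Z. \textbf{118} (1970), 175--179.

\bibitem{GMRS} D. Gluck, K. Magaard, U. Riese and P. Schmid, \emph{The solution of the $k(GV)$-problem}, J. Algebra \textbf{279} (2004), 694--719.

\bibitem{Gorenstein} D. Gorenstein, \emph{Finite Groups}, Harper and Row, New York, 1968.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., Providence, RI, 1998.

\bibitem{GM} R. M. Guralnick and A. Mar\'oti, \emph{On the non-coprime $k(GV)$-problem}, J. Algebra \textbf{385} (2013), 80--101.

\bibitem{GR} R. M. Guralnick and G. R. Robinson, \emph{On the commuting probability in finite groups}, J. Algebra \textbf{300} (2006), 509--528.

\bibitem{GT} R. M. Guralnick and P. H. Tiep, \emph{The non-coprime $k(GV)$ problem}, J. Algebra \textbf{293} (2005), 185--242.

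\bibitem{HH} P. Hall and G. Higman, \emph{On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem}, Proc. London Math. Soc. (3) \textbf{6} (1956), 1--42.

\bibitem{Isaacs} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, New York, 1976.

\bibitem{Keller} T. M. Keller, \emph{Fixed conjugacy classes of normal subgroups and the $k(GV)$-problem}, J. Algebra \textbf{305} (2006), 457--486.

\bibitem{KY} T. M. Keller and Y. Yang, \emph{Regular and $p$-regular orbits of solvable linear groups}, arXiv preprint, 2011.

\bibitem{Knorr} R. Kn\"orr, \emph{On the number of characters in a $p$-block of a $p$-solvable group}, Illinois J. Math. \textbf{28} (1984), 181--210.

\bibitem{KR} L. G. Kov\'acs and G. R. Robinson, \emph{On the number of conjugacy classes of a finite group}, J. Algebra \textbf{160} (1993), 441--460.

\bibitem{LP} M. W. Liebeck and L. Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra \textbf{198} (1997), 538--562.

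\bibitem{Nagao} H. Nagao, \emph{On a conjecture of Brauer for $p$-solvable groups}, J. Math. Osaka City Univ. \textbf{13} (1962), 35--38.

\bibitem{Navarro} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge University Press, Cambridge, 1998.

\bibitem{RT} G. R. Robinson and J. G. Thompson, \emph{On Brauer's $k(B)$-problem}, J. Algebra \textbf{184} (1996), 1143--1160.

\bibitem{Schmid} P. Schmid, \emph{The Solution of the $k(GV)$ Problem}, Imperial College Press, London, 2007.

\bibitem{Wolf} T. R. Wolf, \emph{Sylow-$p$-subgroups of $p$-solvable subgroups of $\GL(n,p)$}, Arch. Math. (Basel) \textbf{43} (1984), 1--10.

\end{thebibliography}

\end{document}
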